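# Stochastic isentropic Euler equations: infinite-energy data, uniform-in-time bounds, and stationary solutions without damping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stochastically forced isentropic Euler equations on the circle, for every $\gamma>1$. We construct global martingale entropy solutions assuming only $\rho_0u_0\in L^1$ and $\rho_0\in L^{(\gamma+1)/2}$. The initial energy may be infinite, yet all moments are finite at positive times. For bounded noise coefficients, we bound all moments in the centre-of-mass frame uniformly in time, without damping or viscosity. This yields stationary solutions. For the homogeneous noise proposed by Berthelin and Vovelle, we show that stationary solutions exist modulo Galilean transformations, and only in that sense.

## 1. Introduction

### 1.1 Setting

Let $\gamma>1$ and $\theta=(\gamma-1)/2$. On $\mathbb T=\mathbb R/\mathbb Z$ consider
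$$
d\rho+\partial_x(\rho u)\,dt=0,\qquad d(\rho u)+\partial_x\Big(\rho u^2+\tfrac{\theta^2}{\gamma}\rho^\gamma\Big)dt=\rho\,\sigma\cdot dW, \tag{1}
$$
where $W=(W_k)_{k\ge1}$ is a sequence of independent Brownian motions. Write $U=(\rho,m)$ with $\rho\ge0$ and $m=\rho u$, and set $u=0$ where $\rho=0$. By scaling, we always take $\int\rho\,dx=1$. Put
$$
a=\rho^\theta,\qquad R=1+|u|+a,\qquad M_r=\int_{\mathbb T}\rho R^r\,dx .
$$
Finite energy means $M_2<\infty$. Suprema in time of such integrals are essential suprema. Our hypothesis on the noise is
$$
\sigma=\sigma(x,\rho,u)\in C(\mathbb T\times[0,\infty)\times\mathbb R;\ell^2),\qquad |\sigma|\le AR. \tag{2}
$$
This is the hypothesis of [BV], with continuity understood in $\ell^2$ rather than componentwise, so that the Itô coefficient $|\sigma|^2$ is continuous.

Let $Z,Z'$ be independent with density proportional to $(1-z^2)_+^\lambda$, where $\lambda=\frac{3-\gamma}{2(\gamma-1)}>-\frac12$. The symbol $\mathsf E$ averages over $Z,Z'$ only. Set
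$$
\xi=u+aZ,\qquad \xi'=u+aZ',\qquad v=u+\theta aZ .
$$
The weak entropy pairs are $\eta_g=\rho\,\mathsf E g(\xi)$ and $H_g=\rho\,\mathsf E[v g(\xi)]$. If $g$ is convex, then $\eta_g$ is convex in $U$ [LPT].

**Definition.** A (martingale entropy) *solution* consists of a stochastic basis satisfying the usual conditions and carrying $W$, and an adapted process $U$ with paths in $C([0,\infty);H^{-2})$. We require that $\sup_{[0,T]}M_1+\int_0^TM_2\,dt<\infty$ a.s. for all $T$, and that
$$
d\eta_g+\partial_xH_g\,dt\le \eta_{g'}\,\sigma\cdot dW+\tfrac12|\sigma|^2\eta_{g''}\,dt \tag{3}
$$
a.s. in $\mathcal D'((0,\infty)\times\mathbb T)$ for every convex $g$ with $g''\in C_c(\mathbb R)$. Affine $g$ give (1).

The solution *starts from* $U_0$ if $U(0)=U_0$ and (3) also holds for test functions not vanishing at $t=0$, with initial term $\eta_g(U_0)$. It is *tempered* if $\mathbb E\sup_{[0,T]}M_n<\infty$ for all $n,T$. It is *stationary* if the law of $U(t+\cdot)$ does not depend on $t$.

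### 1.2 Known results

Berthelin and Vovelle [BV] proved existence on $\mathbb T$ when $\rho_0,u_0\in L^2$ and $M_{4p}(U_0)<\infty$ for an integer $p\ge4+\frac1{2\theta}$. Chen, Huang and Wang [CHW] proved existence on the line for data of finite relative energy. They cover general pressure laws, and obtain the local energy inequality for the $\gamma$-law. Finite energy is also the hypothesis of the deterministic theory for unbounded data [LW, CP]. I know of no general existence theorem below that level, even for $\sigma=0$.

The existence of an invariant measure for (1) is left open in [BV, §6]. Kuan, Tawri and Trivisa [KTT] constructed stationary solutions after adding linear damping. The long-time results of [DKTCT] also use damping. Without forcing, bounded periodic solutions converge to constants [CF], but that compactness argument gives no dissipation rate to set against the energy injected by noise.

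### 1.3 New results

**Theorem 1 (existence and regularization).** Assume (2) and $M_1(U_0)<\infty$. There is a global solution starting from $U_0$ with the following properties, for all $n\ge2$ and $T>1$.

(a) $\mathbb E\sup_{[0,T]}M_1^n<\infty$, and $\mathbb E\sup_{[t,T]}M_n\le Ct^{-n}$ for $0<t\le1$.

(b) If $M_r(U_0)<\infty$ for some $r\ge1$, then $\int_0^TM_{r+1}\,dt<\infty$ a.s. If moreover $r\ge2$, then $\mathbb E\sup_{[0,T]}M_r^n<\infty$.

The hypothesis says that $\rho_0u_0\in L^1$ and $\rho_0\in L^{(\gamma+1)/2}$. It is the weakest possible for this notion of solution. Indeed, every non-affine convex $g$ dominates $c|\xi|$ plus an affine function. So if $U_0$ and one nontrivial convex entropy $\eta_g(U_0)$ are integrable, then $M_1(U_0)<\infty$.

By truncating $g''$ and using (a), inequality (3) extends for $t>0$ to all convex $g\in C^2$ of polynomial growth. By (b), for finite-energy data it holds up to $t=0$ for all convex $g\in C^2$ of at most quadratic growth. This includes the local energy inequality.

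**Theorem 2 (uniform bounds).** Assume also $|\sigma|\le A$, and let $\bar u=\int m\,dx$. Every tempered solution, and the solution of Theorem 1, satisfies
$$
\limsup_{t\to\infty}\ \mathbb E\sup_{[t,t+1]}\int\rho\,\big(|u-\bar u|+\rho^\theta\big)^n dx\le C(n,\gamma,A)\qquad(n\ge2).
$$
The constant does not depend on the initial data.

The *co-moving version* of a solution has density $\rho(t,x+X(t))$ and velocity $u(t,x+X(t))-\bar u(t)$, where $X(t)=\int_0^t\bar u$.

**Theorem 3 (stationary solutions).**

(a) Let $\sigma$ be bounded, continuous and odd: $\sigma(-x,\rho,-u)=-\sigma(x,\rho,u)$. Then (1) has a tempered stationary solution.

(b) Let $\sigma_{2k-1}=s_k\cos2\pi kx$ and $\sigma_{2k}=s_k\sin2\pi kx$, with $0<\sum_{k\ge1}s_k^2<\infty$. Then (1) has no stationary solution. It does have a tempered solution whose co-moving version is stationary.

Case (b) is the homogeneous forcing discussed in [BV, §6]. We make no claim about uniqueness of solutions or of stationary laws.

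### 1.4 Method and quoted results

On the line, one gains a velocity moment by dispersion [LPT]. This mechanism is absent on the circle, where we use interactions between fluid particles instead. Our tools are the kinetic formulation of [LPT] and interaction functionals of the type used by Glimm, Bony and Varadhan; see [GP]. As in hypocoercivity, we add such functionals to an entropy to make its dissipation visible. The new ingredients are the two Lyapunov functionals of Lemma 6 and Proposition 8.

We quote two results on the Euler system.

**(BV)** [BV, Theorem 3.2 and §5.3]. Let $U_0$ be smooth with $\rho_0>0$. Let $\sigma$ be smooth and compactly supported, with finitely many nonzero components. On each $[0,T]$, system (1) with added viscosity $\varepsilon\partial_x^2U$ has a unique bounded solution, and $R$ is bounded by a deterministic constant independent of $\varepsilon$. Along a subsequence $\varepsilon\to0$, these solutions converge in law in $L^2_{t,x}$ to a solution of (1) starting from $U_0$. (The factor $\frac12$ in (3) is that of the entropy balance in [BV, Theorem 3.2].)

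**(CP)** [CP, §§5–7], building on [LPS, LPT]. Let $U^j$ be deterministic functions on $Q=(t,T)\times\mathbb T$, with $\rho^j(R^j)^n$ bounded in $L^1(Q)$ for each $n$. Suppose that $\partial_t\eta_g(U^j)+\partial_xH_g(U^j)$ is precompact in $H^{-1}_{\rm loc}(Q)$ for every $g\in C_c^2(\mathbb R)$. Then a subsequence of $U^j$ converges a.e.

## 2. Nonlocal entropies

In Sections 2–4, $U$ is a tempered solution, and $\sigma$ may be any progressively measurable field with $|\sigma|\le AR$. Constants $c,C>0$ and exponents $q$ may change from line to line. We write $\langle\xi\rangle=(1+\xi^2)^{1/2}$.

Since $\lambda>-\frac12$, the density of $Z$ is in $L^2$. Hence
$$
\mathsf E|F(\xi)|\le Ca^{-1/2}\|F\|_{L^2(\mathbb R)}. \tag{4}
$$
We always have $\langle\xi\rangle\le R$, and $\langle\xi\rangle\ge R/3$ when $|Z|\ge\frac12$ and $uZ\ge0$. Thus, for positive nondecreasing $F$ with $F(3r)\le CF(r)$,
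$$
\mathsf EF(\langle\xi\rangle)\asymp F(R). \tag{5}
$$
Finally,
$$
\mathsf E\langle\xi\rangle^{-1}\le CR^{-1/2}. \tag{6}
$$
This follows from (4) if $a\ge R/4$, and from $1+|\xi|\ge R/2$ otherwise.

### The kinetic equation

Let $\mathcal P$ be the set of probability measures on $\mathbb T\times\mathbb R$ with all moments finite, and write $f(\phi)=\int\phi\,df$. Define $f[U]\in\mathcal P$ by
$$
f[U](\phi)=\int\rho\,\mathsf E\phi(x,\xi)\,dx .
$$
Under this measure, $v=\theta\xi+(1-\theta)u(x)$.

The defect in (3) is linear in $g$, vanishes for affine $g$, and is nonnegative for convex $g$. As in [LPT], it therefore equals $\int g''(\xi)\mu(dt,dx,d\xi)$ for a random measure $\mu\ge0$. Integrating in $x$ and letting $g\uparrow\xi^{2n}$ shows that, on bounded time intervals, all moments of $\mu$ have finite expectation.

Consequently $f[U(t)]$ agrees for a.e. $t$ with an adapted càdlàg $\mathcal P$-valued process $f_t$ satisfying
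$$
df_t(\phi)=f_t\big(v\partial_x\phi+\tfrac12|\sigma|^2\partial_\xi^2\phi\big)dt+f_t(\sigma\partial_\xi\phi)\cdot dW-\int\partial_\xi^2\phi\,\mu(dt,dx,d\xi) \tag{7}
$$
for smooth $\phi$ whose derivatives up to order two grow polynomially. For a bounded solution starting from $U_0$, we have $f_0(g)\le\int\eta_g(U_0)\,dx$ for convex $g$.

### Itô's formula

Let $K$ be the periodic function with $K(x)=\frac12-x$ on $(0,1)$ and $K(0)=0$. Then $K'=\delta_0-1$.

A *functional* is a map $\mathcal L=F(P_1,\dots,P_l)$ on $\mathcal P$, with $F$ smooth near the range of $(P_1,\dots,P_l)$. Each $P_i(f)$ is the integral against a tensor power $f^{\otimes r}$ of a kernel $\phi(\xi_1,\dots,\xi_r)$ or $K(x_1-x_2)\phi(\xi_1,\dots,\xi_r)$. Here $\phi$ is smooth, with derivatives up to order two of polynomial growth.

Let $\mathcal L'(f;x,\xi)$ and $\mathcal L''$ be the first and second variations. For $f=f[U]$ define
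$$
\mathcal T\mathcal L=f(v\,\partial_x\mathcal L'),\qquad \mathcal S\mathcal L=f(\sigma\,\partial_\xi\mathcal L'),
$$
$$
\mathcal I\mathcal L=\tfrac12f(|\sigma|^2\partial_\xi^2\mathcal L')+\tfrac12\iint\sigma(x_1)\cdot\sigma(x_2)\,\partial_{\xi_1}\partial_{\xi_2}\mathcal L''\,df\,df .
$$
The operator $\mathcal T$ is a derivation, and it annihilates functionals of the $\xi$-marginal. For $B=\iint K(x_1-x_2)\phi(\xi_1,\xi_2)\,df\,df$, the identity $K'=\delta_0-1$ gives
$$
\mathcal TB=\theta\int\rho^2\,\mathsf E\big[(\xi-\xi')\phi(\xi,\xi')\big]dx-\iint(v_1-v_2)\phi(\xi_1,\xi_2)\,df\,df. \tag{8}
$$
We call these two integrals the *local term* and the *mean-field term*.

We call $\mathcal L$ a *nonlocal entropy* if $\partial_\xi^2\mathcal L'\ge0$ for all $f\in\mathcal P$.

**Lemma 4.** If $\mathcal L$ is a nonlocal entropy, then
$$
d\mathcal L(f_t)\le(\mathcal T+\mathcal I)\mathcal L\,dt+\mathcal S\mathcal L\cdot dW,
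$$
in the sense that the difference of the two sides integrates to a nonincreasing process.

*Proof.* We show that, for every functional, equality holds after subtracting
$$
\int\!\!\int_0^1\partial_\xi^2\mathcal L'\big((1-r)f_{t-}+rf_t;x,\xi\big)\,dr\,\mu(dt,dx,d\xi)
$$
from the right-hand side. For $\mathcal L=f(\phi)$ this is (7).

The identity is preserved under smooth functions of finitely many functionals. For the continuous part, this is Itô's formula. At a jump we have $f_t-f_{t-}=-\partial_\xi^2\mu(\{t\},\cdot)$, and we integrate along the segment from $f_{t-}$ to $f_t$. The identity thus holds for kernels that are finite sums of smooth tensor products. It extends to smooth kernels by approximation in a polynomially weighted $C^2$ norm.

Finally, approximate $K$ by even mollifications, which converge to $K$ boundedly and everywhere. All terms except the transport term converge by dominated convergence. The transport term converges because translations are continuous in $L^2(\mathbb T;L^1(\mathbb R))$. Indeed, the density of $f[U]$ multiplied by any power of $R$ lies in this space, with norm bounded by some $M_n$. $\square$

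**Lemma 5 (moving frames).** Let $X(t)=\int_0^t\dot X$ and $d\dot X=\alpha\cdot dW$. Assume that $\alpha$ is bounded and progressively measurable, and that $\dot X(0)$ is $\mathcal F_0$-measurable with all moments finite. Then the density $\rho(t,x+X)$ and velocity $u(t,x+X)-\dot X$ form a tempered solution with noise field $\sigma(t,x+X)-\alpha$.

*Proof.* Apply (7) and Itô's formula to $f_t(\phi(x-X,\xi-\dot X))$, again approximating by tensor products. The transport velocity becomes $v-\dot X$, and the martingale coefficient becomes $\sigma-\alpha$. The second-order coefficient is $\frac12(|\sigma|^2-2\sigma\cdot\alpha+|\alpha|^2)$. The measure $\mu$ is translated and remains nonnegative. $\square$

## 3. Gain of moments

A *weight* is a smooth, even, convex function $h\not\equiv0$ that vanishes on $[-1,1]$ and satisfies
$$
rh'(r)+r^2h''(r)\le C\tilde h(r)\quad(r\ge1),\qquad\text{where }\tilde h(r)=r+h(r).
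$$
Then $\tilde h$ is doubling and of polynomial growth, $\tilde h(r)/r$ is nondecreasing, and $\tilde h\le Ch$ for large arguments. For each $p\ge1$ there is a weight with $\tilde h(r)\asymp r^p$. Set
$$
Y_p=f(\langle\xi\rangle^p),\qquad Y=Y_1,\qquad Y_h=f(\langle\xi\rangle+h),\qquad J_h=\int\rho R\,\tilde h(R)\,dx .
$$
For $f=f[U]$, (5) gives $Y_p\asymp M_p$ and $Y_h\asymp\int\rho\,\tilde h(R)$.

**Lemma 6.** For each weight $h$ and each $s\ge2$ there is a nonlocal entropy $\mathcal L$ such that $\mathcal L\asymp YY_h$, $|\mathcal S\mathcal L|\le C\mathcal L$, and
$$
(\mathcal T+\mathcal I)\mathcal L\le-\frac cs\,J_h+Cs^q\qquad\text{whenever }Y\le s. \tag{9}
$$
All constants depend only on $h,\gamma,A$.

*Proof.* Fix a smooth $\zeta$ with $\mathbf 1_{[-2,2]}\le\zeta\le\mathbf 1_{[-3,3]}$. Put $g=\operatorname{sgn}(\xi)h$ and $\chi=\zeta(\xi/s)-\frac14$, and define
$$
B=\iint K(x_1-x_2)\,g(\xi_1)\chi(\xi_2)\,df\,df,\qquad \mathcal L=YY_h+\frac\varepsilon s B .
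$$
We have $|B|\le Y_h$ and $|\chi''|\le Cs\langle\xi\rangle^{-3}$. Also,
$$
\partial_\xi^2(YY_h)'=(Y_h+Y)\langle\xi\rangle^{-3}+Yh'',\qquad |\partial_\xi^2B'|\le h''+Y_h|\chi''| .
$$
Since $1\le Y\le Y_h$, a small $\varepsilon$ independent of $s$ gives $\mathcal L\asymp YY_h$ and
$$
0\le\partial_\xi^2\mathcal L'\le C\big(Y_h\langle\xi\rangle^{-3}+Yh''\big). \tag{10}
$$

*The local term* of $\mathcal TB$ is $\theta\int\rho^2(\Lambda_1-\frac14\Lambda_2)\,dx$, where
$$
\Lambda_1=\mathsf E[(\xi-\xi')g(\xi)\zeta(\xi'/s)],\qquad \Lambda_2=\mathsf E[aZ\,g(\xi)].
$$
For $r\ge0$, monotonicity of $g$ and convexity of $h$ give
$$
g(u+r)-g(u-r)\ge h(|u|+r)-h(|u|)\ge h(r).
$$
By the symmetry of $Z$, it follows that $\Lambda_2\ge c\,a\,h(a/2)\ge0$.

If $|u|>a+3s$, then $\Lambda_1=0$. If $|u|\le a+3s$ and $a\ge Ls$, with $L$ a large constant, then $|\xi|\le3a$ and (4) gives
$$
\Lambda_1\le C\,a\,h(3a)(s/a)^{1/2}\le CL^{-1/2}a\,h(a/2)\le\tfrac14\Lambda_2 .
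$$
In the remaining case $R\le Cs$. Hence the local term is at most $Cs^q$.

*The mean-field term* is $f(vg)f(\chi)-f(g)f(v\chi)$. If $Y\le s$, Markov's inequality gives $f(\chi)\ge\frac14$. Both $u\,\mathsf Eg(\xi)$ and $\Lambda_2$ are nonnegative, so
$$
\mathsf E[vg(\xi)]=u\,\mathsf Eg(\xi)+\theta\Lambda_2\ge\min(1,\theta)\,\mathsf E[|\xi|h(\xi)] .
$$
By (5), $f(vg)f(\chi)\ge cJ_h-C$. Also $|f(g)f(v\chi)|\le CsY_h$. Therefore
$$
\mathcal T\mathcal L=\frac\varepsilon s\,\mathcal TB\le-\frac csJ_h+CY_h+Cs^q. \tag{11}
$$

*The noise terms.* We have $f(|\sigma|)\le CY$ and $f(|\sigma||h'|)\le CY_h$. Thus $|\mathcal S\mathcal L|$ and the double integral in $\mathcal I\mathcal L$ are at most $CYY_h$.

For $|\xi|\le R$ we have $h''(\xi)\le C\langle\xi\rangle^{-1}\tilde h(R)/R$. By (10) and (6),
$$
f(|\sigma|^2\partial_\xi^2\mathcal L')\le CY_hM_{3/2}+CY\int\rho R^{1/2}\tilde h(R).
$$
The functions $R^{1/2}$ and $\tilde h(R)/R$ are nondecreasing in $R$. Chebyshev's association inequality for the measure $\rho R\,dx$ therefore gives
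$$
M_{3/2}\int\rho\,\tilde h(R)\le M_1\int\rho R^{1/2}\tilde h(R).
$$
So, when $Y\le s$, both $\mathcal I\mathcal L$ and the term $CY_h$ in (11) are at most $Cs\int\rho R^{1/2}\tilde h(R)$. For $C'$ large, the part of this integral where $R\ge C's^4$ is absorbed by $\frac c{2s}J_h$. The rest is at most $Cs^q$. $\square$

**Proposition 7.** The following estimates hold uniformly over tempered solutions, for given $\gamma$ and $A$.

(i) For $r\ge2$, $p\ge1$ and a stopping time $\tau\le T$,
$$\mathbb E\big[\sup\nolimits_{[\tau,T]}Y_r^p\,\big|\,\mathcal F_\tau\big]\le C(r,p,T)\,Y_r(\tau)^p .$$

(ii) If $Y(0)\le y_0$, then $\mathbb E\sup_{[0,T]}Y^p\le C(p,T,y_0)$ for all $p$.

(iii) For $n\ge2$ there are $C,q$ such that $\mathbb EY_n(t)\le Ct^{-n}\,\mathbb E\sup_{[0,t]}Y^q$ for $0<t\le1$.

(iv) If $h$ is a weight and $Y_h(0)\le y_0$, then $\int_0^TJ_h\,dt$ is bounded in probability, in terms of $h,T,y_0$.

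*Proof.* (i) $Y_r$ is a nonlocal entropy with $\mathcal TY_r=0$ and $|\mathcal SY_r|+\mathcal IY_r\le CY_r$. Apply Lemma 4 and the Burkholder–Davis–Gundy and Gronwall inequalities.

(ii) Use Lemma 6 with $\tilde h(r)\asymp r$, so that $\mathcal L\asymp Y^2$ and $J_h\asymp Y_2$. Choose $q_1\ge1$ such that the right side of (9) is nonpositive whenever $s\ge2$ and $Y_2\ge s^{q_1}$. Let
$$
\tau=T\wedge\inf\{t:\ Y>s\ \text{ or }\ Y_2<s^{q_1}\}.
$$
Up to time $\tau$ we have $d\mathcal L\le\mathcal S\mathcal L\cdot dW$ with $|\mathcal S\mathcal L|\le C\mathcal L$. So all moments of $\sup_{[0,\tau]}Y$ are bounded independently of $s$.

Outside an event of probability $C_ps^{-p}$ we thus have $\sup_{[0,\tau]}Y<s$. In that case, right continuity gives $\tau=T$ or $Y_2(\tau)\le s^{q_1}$. Using (i) and $Y\le Y_2$, we obtain
$$
\mathbb P\big(\sup\nolimits_{[0,T]}Y>s^{q_1+1}\big)\le C_ps^{-p}
$$
for all $p$ and all $s\ge2$. This proves (ii).

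(iii) Use Lemma 6 with $\tilde h(r)\asymp r^{2n}$. Let $\tau=\inf\{t:Y>s\}$ and $y(t)=\mathbb E[\mathcal L(f_t)\mathbf 1_{t<\tau}]$. Before $\tau$,
$$
J_h\ge cY_{2n}^{1+1/(2n)}\ge c(\mathcal L/s)^{1+1/(2n)} .
$$
Since $\mathcal L\ge0$, Lemma 4 and Jensen's inequality give, for all $t_1<t_2$,
$$
y(t_2)-y(t_1)\le\int_{t_1}^{t_2}\big(Cs^q-cs^{-3}y^{1+1/(2n)}\big)dt .
$$
Comparison with the corresponding differential equation yields $y(t)\le Cs^{q}t^{-2n}$ for $t\le1$, whatever the value of $y(0)$. With $Y^*=\sup_{[0,t]}Y$, Cauchy–Schwarz and Markov's inequality now give
$$
\mathbb EY_n(t)\le\sum_{j\ge0}\mathbb E\big[Y_{2n}(t);Y^*<2^{j+1}\big]^{1/2}\,\mathbb P(Y^*\ge2^j)^{1/2}\le Ct^{-n}\big(\mathbb E(Y^*)^{q+2}\big)^{1/2}.
$$
As $Y^*\ge1$, this proves (iii).

(iv) With $\tau$ as in (iii), estimate (9) gives $\mathbb E\int_0^{T\wedge\tau}J_h\,dt\le C(s,h,T,y_0)$. By (ii), $\mathbb P(\tau<T)\to0$ uniformly as $s\to\infty$. $\square$

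## 4. Dissipation of large energies

Put $V=Y_2^{1/2}$ and $\beta=1/(3\theta+3)$.

**Proposition 8.** Assume $|\sigma|\le A$. There is a nonlocal entropy $\mathcal L$ with $V^2\le\mathcal L\le CV^2$ and $|\mathcal S\mathcal L|\le CV$, such that
$$
(\mathcal T+\mathcal I)\mathcal L\le C-cV^\beta\qquad\text{whenever }\int m\,dx=0 .
$$
The constants depend only on $\gamma$ and $A$.

*Proof.* Let $\delta=\min(1,1/\theta)$ and
$$
\Psi(z)=e^{-z^2},\qquad \psi_1(z)=z\langle z\rangle^{-2-\delta},\qquad \psi_3(z)=z\langle z\rangle^{-1/2}.
$$
We measure concentration of the velocities by $N\in(0,1]$, where
$$
N^2=\iint\Psi(\xi_1-\xi_2)\,df\,df .
$$
If $p_j=f(\{j\le\xi<j+1\})$, then $N^2\asymp\sum p_j^2$. Write $F*f$ for convolution with the $\xi$-marginal. Young's inequality for sequences shows that, if $0\le F(z)\le C\langle z\rangle^{-1-\delta}$, then
$$
\|F*f\|_{L^2}+\|F*f\|_{L^\infty}\le CN,\qquad\iint F(\xi_1-\xi_2)\,df\,df\le CN^2. \tag{12}
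$$
It also gives $(f\otimes f)(|\xi_1-\xi_2|\le\ell)\le C\ell N^2$ for $\ell\ge1$. Taking $\ell=1/N$, we find
$$
\iint\langle\xi_1-\xi_2\rangle^{-\delta}df\,df\le CN^\delta. \tag{13}
$$

Define
$$
\begin{aligned}
B_1&=-\iint K(x_1-x_2)\,\psi_1(\xi_1-\xi_2)\,df\,df,\\
B_2&=\iiint K(x_1-x_2)\,(\xi_1-\xi_2)\,\Psi(\xi_1-\xi_3)\,df\,df\,df,\\
B_3&=-\iint K(x_1-x_2)\,\psi_3(\xi_1-\xi_2)\,df\,df .
\end{aligned}
$$
The functional $B_1$ will act when the velocities are spread out, and $B_2$ when they are concentrated. The functional $B_3$ controls large densities.

**Step 1: three transport estimates.** Let $f=f[U]$ with $\int m=0$, so that $f(\xi)=f(v)=0$. Put
$$
G=1+\int\rho^2a^{3/2}dx,\qquad b=\frac\theta{3\theta+2}.
$$
Jensen's inequality for $\rho\,dx$ gives $\int\rho a^{1/2}\le G^b$. Splitting at $\rho=1$ gives $\int\rho a^{3/2}\le G$. We claim that
$$
\mathcal TB_1\le-c_1+CN^\delta+CNG^b, \tag{14}
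$$
$$
\mathcal TB_2\le-c_2V^2N^2+CNG, \tag{15}
$$
$$
\mathcal TB_3\le-c_3G+C_3V^{3/2}. \tag{16}
$$

For (14), restrict the local term of $-B_1$ to $\rho\ge\frac12$ and $|Z-Z'|\ge1$. Since $\theta\delta\le1$ and the mass is one, it is at least
$$
c\int_{\rho\ge1/2}\rho^{2-\theta\delta}dx\ge c\int_{\rho\ge1/2}\rho\,dx\ge c_1 .
$$
The mean-field term of $-B_1$ equals
$$
\iint(\xi_1-\xi_2)\psi_1(\xi_1-\xi_2)\,df\,df+2f\big((v-\xi)\,\psi_1*f\big).
$$
The first part is at most $CN^\delta$ by (13). Since $|v-\xi|\le Ca$, (4) and (12) bound the second part by $CN\int\rho a^{1/2}$. This proves (14).

For (15), use (8) with $\phi=(\xi_1-\xi_2)(\Psi*f)(\xi_1)$. The third variable contributes no transport, because the kernel does not depend on $x_3$. By (4) and (12), the local term is at most $CN\int\rho^2a^{3/2}$. Because $f(\xi)=f(v)=0$, the mean-field term equals
$$
f(v\xi)\,N^2+f\big(v\xi\,\Psi*f\big).
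$$
Here $f(v\xi)\ge\min(1,\theta)(V^2-1)$. Pointwise, $v\xi=\xi^2+(\theta-1)aZ\xi\ge-Ca^2$. So the mean-field term is at least $c_2(V^2-1)N^2-CN\int\rho a^{3/2}$. Since $N^2\le NG$, this proves (15).

For (16), the local term of $-B_3$ is at least $c\int_{\rho\ge1}\rho^2a^{3/2}\ge c(G-2)$. The mean-field term is at most $CV^{3/2}$, by Cauchy–Schwarz and $f(v^2)\le CV^2$.

**Step 2: combining them.** Set
$$
\nu=V^{1/2}N,\qquad\Gamma=V^{-3/2}G,\qquad w=(N^2+V^{-2\beta})^{-1/2}.
$$
For constants $L,\kappa>0$, let
$$
B=wB_1+V^{-1}B_2+(L+\kappa\nu^2)V^{-3/2}B_3 .
$$
The three coefficients are annihilated by $\mathcal T$.

Either $CN^\delta\le c_1/2$, or $N\ge c$ and $w\le C$. In both cases $CwN^\delta\le\frac{c_1}2w+C$. Next, $w\le V^\beta$ and $\beta\le\frac{1-3b}2=\frac1{3\theta+2}$, so
$$
wNG^b\le V^{\beta-(1-3b)/2}\,\nu\,\Gamma^b\le\nu(1+\Gamma).
$$
Thus (14)–(16) give
$$
\mathcal TB\le-\tfrac{c_1}2w-c_2\nu^2+C_4(1+\nu+\nu\Gamma)+(L+\kappa\nu^2)(C_3-c_3\Gamma),
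$$
with $C_4$ independent of $L$ and $\kappa$. Choose $\kappa=c_2/(2C_3)$. Then choose $L$ such that $c_3(L+\kappa\nu^2)\ge C_4\nu$ for all $\nu\ge0$. We obtain $\mathcal TB\le C-c(w+\nu^2)$.

If $N\le V^{-\beta}$, then $w\ge V^\beta/\sqrt2$. Otherwise $\nu^2\ge V^{1-2\beta}\ge V^\beta$. Hence
$$
\mathcal TB\le C-cV^\beta. \tag{17}
$$

**Step 3: $B$ is a bounded perturbation.** Write $P\prec(k,d)$ if
$$
|P|+|\mathcal SP|+|\mathcal IP|\le Ck,\qquad \sup_{x,\xi}|\partial_\xi^2P'|\le Cd
$$
for all $f\in\mathcal P$ and all Borel fields $|\sigma|\le A$. The product and chain rules give two facts:

- If $P\prec(k,d)$ and $Q\prec(k',d')$, then $PQ\prec(kk',kd'+k'd)$.
- If $P>0$ and $P\prec(P,d)$, then $P^r\prec(P^r,P^{r-1}d)$ for every real $r$.

From the definitions and (12),
$$
V^2\prec(V^2,1),\qquad N^2\prec(N^2,N),\qquad B_1\prec(N^2,N),\qquad B_3\prec(V^{1/2},1).
$$
Also $B_2\prec(V,V)$. Indeed, its kernel and the $\xi$-derivatives of order at most two are bounded both by $C\langle\xi_1-\xi_2\rangle$ and by $C\langle\xi_3-\xi_2\rangle$. The second derivative in $\xi_2$ vanishes.

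Since $w^{-2}\prec(w^{-2},w^{-1})$, we have $w\prec(w,w^2)$. As $wN\le1$, it follows that $wB_1\prec(1,1)$. Likewise
$$
V^{-1}B_2\prec(1,1),\qquad L+\kappa\nu^2\prec(V,V),\qquad V^{-3/2}B_3\prec(V^{-1},V^{-1}).
$$
Therefore $B\prec(1,1)$.

Now take $\mathcal L=L'V^2+B$ with $L'$ large. Since $\partial_\xi^2(V^2)'=2$, this is a nonlocal entropy with $V^2\le\mathcal L\le CV^2$. We have $\mathcal TV^2=0$, $\mathcal IV^2\le A^2$ and $|\mathcal SV^2|\le2AV$. Together with (17), this proves the proposition. $\square$

**Proof of Theorem 2.** By Theorem 1(a), whose proof does not use this section, the solution of Theorem 1 is tempered after time $1$. So it suffices to treat tempered solutions. Since $d\bar u=(\int\rho\sigma)\cdot dW$, Lemma 5 lets us pass to the co-moving version. It has zero momentum and a noise field bounded by $2A$.

With $\alpha=\beta/2$, Proposition 8 and Lemma 4 give
$$
d\mathcal L\le(C-c\mathcal L^\alpha)dt+\mathcal S\mathcal L\cdot dW,\qquad|\mathcal S\mathcal L|^2\le C\mathcal L .
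$$
We turn this sublinear drift into uniform moment bounds, in the spirit of [PR]. Fix $p\ge3$ and $T>0$. For a large constant $r_0$, put $r(t)=r_0+T-t$ and $z=(\mathcal L-r)_+$. On $[0,T]$, the drift of $z^p$ is at most
$$
-c\,\mathcal L^\alpha z^{p-1}+C\mathcal Lz^{p-2}.
$$
This is positive only if $0<z\le C\mathcal L^{1-\alpha}$. For large $r_0$, that forces $r<\mathcal L\le2r$. So the drift is at most
$$
Cr^{1+(1-\alpha)(p-2)}\mathbf 1_{\mathcal L>r}\le Cr^{-1-\alpha}\mathcal L^p ,
$$
with $C$ independent of $r_0$. The locally bounded function $y(t)=\mathbb E\mathcal L(f_t)^p$ therefore satisfies
$$
y(T)\le2^pr_0^p+2^p\,\mathbb E(\mathcal L(f_0)-T)_+^p+C\int_0^T(r_0+T-t)^{-1-\alpha}y(t)\,dt .
$$
Choose $r_0=r_0(p,\gamma,A)$ so that the last kernel has integral at most $\frac12$. Taking suprema shows that $y$ is bounded. Taking upper limits then gives $\limsup y\le2^{p+1}r_0^p$.

Thus every moment of $Y_2(t)$ is asymptotically bounded by a constant independent of the data. Apply Proposition 7(i) with $r=2$ on $[t-1,t]$, and then (iii) on the same interval. This bounds $\limsup\mathbb EY_n(t)$. Applying (i) with $r=n$ on $[t,t+1]$ finishes the proof. $\square$

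## 5. Compactness and existence

Let $\mathcal X=C([0,\infty);H^{-2})\cap L^1_{\rm loc}([0,\infty)\times\mathbb T)$. The following is a form of stochastic compensated compactness; compare [FN, BV, CHW].

**Proposition 9.** Let $\sigma^j\to\sigma$ locally uniformly, all satisfying (2) with the same $A$. Let $U^j$ be tempered solutions with coefficients $\sigma^j$, on time intervals exhausting $[0,\infty)$, extended constantly afterwards. Let $h$ be a weight with $h(r)/r\to\infty$. Assume that, for all $n$ and $0<t<T$:

1. $\sup_j\mathbb E\sup_{[t,T]}M_n(U^j)<\infty$;
2. $\sup_{[0,T]}M_1(U^j)+\int_0^TJ_h(U^j)\,dt$ is bounded in probability.

Then a subsequence converges in law in $\mathcal X$ to a solution with coefficient $\sigma$. If $U^j$ starts from $U^j_0$, with $U_0^j\to U_0$ in $L^1$ and $\int\rho_0^j\tilde h(R_0^j)$ bounded, then the limit starts from $U_0$.

The same conclusions hold if all noise fields have the form $\sigma(x)-\int\rho\sigma\,dx$, for a fixed $\sigma\in C(\mathbb T;\ell^2)$.

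*Proof.* We will use the tail bound
$$
\int_0^T\!\!\int_{R>k}\rho R^2\,dx\,dt\le\frac k{\tilde h(k)}\int_0^TJ_h\,dt. \tag{18}
$$

*Tightness in $C([0,T];H^{-2})$.* We have $\|U\|_{H^{-1}}\le CM_1$. The drift in (1) has $H^{-2}$ norm at most $CM_2$. By (18), its time integral has a uniform modulus of continuity with high probability. For the noise, Minkowski's inequality gives
$$
\sum_k\|\rho\sigma_k\|_{H^{-1}}^2\le C\Big(\int\rho|\sigma|\,dx\Big)^2\le CM_1^2 .
$$
After stopping, Kolmogorov's criterion applies to the stochastic integral. Tightness follows from the Arzelà–Ascoli theorem.

*Tightness in $L^1_{\rm loc}$.* On $Q=(t,T)\times\mathbb T$, for $g\in C_c^\infty(\mathbb R)$, equation (7) reads
$$
\partial_t\eta_g+\partial_xH_g=\mu_g+\partial_t\mathcal M_g,\qquad \mathcal M_g=\int_t^{\,\cdot}\eta_{g'}\,\sigma\cdot dW .
$$
Here $\mu_g$ collects the defect measure and the Itô term. Its expected total variation is uniformly bounded, by assumption 1 and (7) with $\phi=\xi^2$.

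By assumption 1 and Kolmogorov's criterion, $\mathcal M_g$ is bounded in expectation in $C^{1/8}([t,T];L^2)$. The operator $\partial_t$ maps bounded subsets of this space to precompact subsets of $H^{-1}(Q)$. To see this, mollify in time: the error is uniformly small in $L^2$, and the derivative of the mollification is bounded in $L^2$.

Take a countable uniformly dense family of functions $g$, and countably many sets $Q$ exhausting $(0,\infty)\times\mathbb T$. Given $\varepsilon>0$, Markov's inequality provides deterministic bounds for all the quantities just listed, for all $\sup_{[t,T]}M_n$, and for those in assumption 2. We choose them to hold simultaneously with probability at least $1-\varepsilon$, for each $j$.

Consider any sequence of paths obeying these bounds. The distributions $\partial_t\eta_g+\partial_xH_g$ are bounded in $W^{-1,4}(Q)$. They are sums of bounded measures and $H^{-1}$-precompact terms. By Murat's lemma [M], they are precompact in $H^{-1}_{\rm loc}(Q)$. This extends to all $g\in C^2_c$, since $\|(\eta_g,H_g)\|_{L^2(Q)}\le C\|g\|_\infty$. By (CP), a subsequence converges a.e. By (18), it converges in $L^1_{\rm loc}$ up to $t=0$. This proves tightness.

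*The limit.* By Skorokhod's theorem, we may assume that $(U^j,W^j)\to(U,W)$ a.s. Independence of future Brownian increments from the past passes to the limit. So $W$ is a Brownian sequence for the augmented filtration of $(U,W)$. By Fatou's lemma, $m=0$ where $\rho=0$, and the assumed bounds pass to $U$.

Each nonlinear expression in (3) has the form $\rho F^j(x,\rho,u)$. Here $F^j$ is continuous, real or $\ell^2$-valued, converges locally uniformly, and satisfies $|F^j|\le CR^2$. After multiplication by a continuous compactly supported cutoff in $R$, such an expression is bounded and continuous in $(x,\rho,m)$, including at $\rho=0$. With (18), this gives convergence in $L^1((0,T)\times\mathbb T)$, in probability.

The tested stochastic integrands are also bounded by $CM_1$, so they converge in probability in $L^2(0,T;\ell^2)$. Together with $W^j\to W$, this implies convergence in probability of the stochastic integrals [DGT, Lemma 2.1]. Hence (3) passes to the limit. The same cutoff argument gives $\eta_g(U^j_0)\to\eta_g(U_0)$ in $L^1$.

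For the last assertion, note in addition that $\int\rho^j\sigma\,dx\to\int\rho\sigma\,dx$ boundedly and in measure in time. $\square$

**Proof of Theorem 1.** We first choose a weight, following de la Vallée-Poussin. Let $h_1$ be a weight with $h_1''$ supported in $\{1\le|\xi|\le2\}$. Choose $k_i\ge1$ with $k_{i+1}\ge2k_i$ and $\int_{R_0>k_i}\rho_0R_0\le2^{-i}$. Put
$$
h(\xi)=\sum_ik_i\,h_1(\xi/k_i).
$$
Then $rh''(r)\le C$, and so $rh'(r)-h(r)\le Cr$. Thus $h$ is a weight. Moreover $h(r)/r\to\infty$ and $\int\rho_0\tilde h(R_0)<\infty$.

Let $U_0^j$ be the convolution of $U_0$ with the periodic heat kernel at time $1/j$. It is smooth, with positive density and unit mass. By Jensen's inequality, $\int\eta_g(U_0^j)\le\int\eta_g(U_0)$ for every convex $g\ge0$.

Approximate $\sigma$ by projecting onto finitely many modes, cutting off and mollifying. This gives smooth compactly supported $\sigma^j$ with $|\sigma^j|\le2AR$ and $\sigma^j\to\sigma$ locally uniformly. By (BV), there are bounded solutions $U^j$ on $[0,j]$ with these data and coefficients.

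Their initial values $Y_h(0)$ are uniformly bounded. Parts (ii), (iii) and (i) of Proposition 7 give the estimates in (a), uniformly in $j$. Together with part (iv), they verify the assumptions of Proposition 9. We obtain a global solution starting from $U_0$.

If $M_r(U_0)<\infty$, apply Proposition 7(iv) with a weight of growth $|\xi|^r$. If $r\ge2$, apply also Proposition 7(i). All these estimates pass to the limit by Fatou's lemma, which proves (a) and (b). $\square$

## 6. Stationary solutions

**Proof of Theorem 3(a).** Run the preceding construction with $U_0=(1,0)$ and odd approximations $\sigma^j$. The viscous problems in (BV) are invariant under
$$(\rho,m)(x)\mapsto(\rho,-m)(-x).$$
By uniqueness, their solutions have this symmetry, and so do the limits. We obtain a tempered solution with $\bar u\equiv0$. Theorem 2 gives
$$
\sup_{t\ge0}\mathbb E\sup_{[t,t+1]}M_n<\infty\qquad\text{for all }n. \tag{19}
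$$

We now use Krylov–Bogoliubov averaging on path space, as in [BFH]. Let $\tau_j$ be uniform on $[0,j]$ and independent of the stochastic basis. Then $U^j=U(\tau_j+\cdot)$ is a solution driven by $W(\tau_j+\cdot)-W(\tau_j)$. By (19) and Proposition 9, a subsequence converges in law to a tempered solution.

The laws of $U^j$ and $U^j(t+\cdot)$ differ by at most $2t/j$ in total variation. Time shifts are continuous on $\mathcal X$, so the limit is stationary. $\square$

**Proof of Theorem 3(b).** *Existence in the co-moving frame.* For this noise, $\sigma(x+X)=O(X)\sigma(x)$, where $O(X)$ is a block-diagonal rotation of $\ell^2$. For any continuous adapted $X$, the process $\int O(X)^{\mathsf T}dW$ is again a Brownian sequence, by Lévy's theorem.

Take a tempered solution. By Lemma 5 and this rotation, its co-moving version is a solution with zero momentum and noise field $\sigma-\int\rho\sigma$. It satisfies (19) by Theorem 2. The averaging argument above, with the last assertion of Proposition 9, gives a tempered stationary solution $\tilde U$ with zero momentum and noise field $\sigma-\int\tilde\rho\sigma$.

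Apply Lemma 5 to $\tilde U$ with $\dot X(0)=0$ and $\alpha=-\int\tilde\rho\sigma$. The new noise field is $\sigma(x+X)$. After rotating the Brownian motions, we obtain a tempered solution of (1). Its mean velocity is $-\dot X$, so its co-moving version is $\tilde U$.

*Nonexistence in the fixed frame.* Suppose that $U$ is a stationary solution, not necessarily tempered. We have $d\bar u=(\int\rho\sigma)\cdot dW$, with a bounded integrand. So $\langle\bar u(t)\rangle-\langle\bar u(0)\rangle$ is integrable. Its two terms have the same law. Truncating both at level $k$ and letting $k\to\infty$ shows that its mean is zero. Itô's formula then gives
$$
\mathbb E\int_0^t\langle\bar u\rangle^{-3}\Big|\int\rho\sigma\,dx\Big|^2dt'=0 .
$$
Choose $k$ with $s_k\ne0$. By continuity, $\int\rho\sin2\pi kx\,dx=0$ for all times. The mass equation then gives $\int m\cos2\pi kx\,dx=0$ for all times. But, by the momentum equation, the quadratic variation of this last process is at least
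$$
s_k^2\int_0^t\Big(\int\rho\cos^2(2\pi kx)\,dx\Big)^2dt' .
$$
This is positive, since $\rho(t')$ is a probability density for a.e. $t'$. We have reached a contradiction. $\square$
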